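\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fo}{\mathfrak o}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fs}{\mathfrak s}
\newcommand{\DD}{\mathbb D}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\bd}{\mathbf d}
\newcommand{\bl}{\boldsymbol\lambda}
\newcommand{\Hom}{\operatorname{Hom}}

\begin{document}

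\title{Large annihilator unitary dual for classical pairs of infinite rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the irreducible unitary representations of a classical symmetric pair $(G,K)$ of infinite rank in which the vectors with large annihilator in $\operatorname{Lie}K$ are dense. These are the admissible representations of Olshanski. All of them are obtained, by Howe duality, from tensor products of Weil, spinor, Gaussian and tensor representations. This is the completeness statement conjectured by Olshanski. One argument covers the pairs of compact, noncompact and flat type, as well as many nonsymmetric pairs. For $(U(\infty)\times U(\infty),U(\infty))$ we write out the parameters, and we realize each nonzero primitive ideal of $U(\mathfrak{sl}(\infty))$ as the annihilator of an irreducible admissible representation.
\end{abstract}

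\maketitle

\noindent{\footnotesize 2020 AMS Subject classification: Primary 17B65, 22E66, 18M40}\\
{\footnotesize Keywords: finitary Lie algebra, large annihilator condition, tensor module, admissible representation, unitary dual, Howe duality.}

\section{Introduction}

Let $\fk$ be one of the Lie algebras $\mathfrak{sl}(\infty)$, $\mathfrak o(\infty)$, $\mathfrak{sp}(\infty)$. A vector of a $\fk$-module has a \emph{large annihilator} if, for some $n$, it is killed by all matrices in $\fk$ whose first $n$ rows and columns vanish. In infinite rank this requirement replaces the usual finiteness conditions. Dan-Cohen, Penkov and Serganova used it to single out the category $\mathbb T_\fk$ of tensor modules \cite{DPS}, which plays the role of the category of finite-dimensional modules. Penkov and Serganova then used it to build an analogue $\mathcal{OLA}$ of the category $\mathcal O$, and found its simple objects \cite{PS}.

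The third classical category consists of the Harish-Chandra modules of a symmetric pair $(\fg,\fk)$, and its central problem is to find the unitary dual. In infinite rank one should ask for large annihilators in $\fk$ only. For unitary representations this is Olshanski's notion of an \emph{admissible} representation of a pair of groups $(G,K)$. The problem is deep even when $G$ is a limit of compact groups. For instance, the irreducible representations of $U(\infty)\times U(\infty)$ with a vector fixed by the diagonal correspond to the extreme characters of $U(\infty)$, and these depend on infinitely many real parameters \cite{E,V,VK}.

In the 1980s Olshanski constructed large families of irreducible admissible representations out of Weil and spinor representations, and conjectured that such constructions give all of them \cite{O2}. He had settled the pairs of finite rank in \cite{O1}. In infinite rank, spherical representations were studied in \cite{N1,Pi,OO1,OO2}. Beyond the spherical case, the closest results known to us are those of Nessonov for the noncompact groups $GL(\infty)$, $Sp(2\infty)$, $O(2\infty)$ \cite{N2}, and Okounkov's solution of the parallel problem for the infinite symmetric group \cite{Ok}. We know of no earlier classification for a pair of compact type and infinite rank.

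This paper gives the classification for all classical symmetric pairs of infinite rank: the ten of compact type, their noncompact duals, and their motion groups. It also covers nonsymmetric pairs, such as $(K\times\dots\times K,K)$, of the kind considered in \cite{Ner}. In each case $\fg$ consists of the skew-Hermitian finitary matrices over a finite-dimensional real algebra $\DD$ with involution. The main result, Theorem \ref{main}, says that the irreducible admissible representations are, without repetitions,
$$\Hom_\Gamma\big(\pi,\cF(\bd)\big)\otimes T_{\bl}.$$
Here $\cF(\bd)$ is a Fock space attached to a linear-algebraic datum $\bd$ over $\DD$, the compact group $\Gamma$ consists of symmetries of $\bd$, $\pi$ is an irreducible representation of $\Gamma$, and $T_{\bl}$ is a tensor representation. For symmetric pairs the construction is Olshanski's, and what is new is that nothing else exists. Our parameters are uniform in $\DD$, and we do not translate them series by series into those of \cite{O2}.

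In Section 3 we prove an analogue of Harish-Chandra's theorem on $K$-finite vectors: $\fg$ acts on the vectors of finite tensor degree with large annihilator. The proof uses the weak limits of \cite{V,O2} and the comparison of second and fourth moments from \cite{OO1}, together with an estimate which does not depend on the rank. In Section 4 the description of morphisms in $\mathbb T_{\fo(\infty)}$ turns the action of $\fg$ into a diagram calculus. In Section 5 we split off the rigid part of this calculus and apply the duality theorem of Doplicher and Roberts, which produces $\Gamma$. Section 6 contains the classification. As in \cite{O2,Ok}, a representation is recognized there from its lowest level. In Section 7 we return to symmetric pairs and to the primitive ideals discussed in \cite{PS}. No classification of spherical functions is assumed.

\section{The Set-Up}

Hilbert spaces are complex, and their sums and tensor products are completed. The word \emph{graded} means $\mathbb Z/2$-graded, and permutations act on graded tensor products with the sign rule. We write $V$ for the complex span of orthonormal vectors $e_1,e_2,\dots$, and $\ell$ for its completion. By $\mathbb S_\lambda$ we denote a Schur functor, and by $\mathbf S(\cdot)$ the symmetric algebra, taken in the graded sense.

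Let $\DD$ be a finite-dimensional unital real algebra with an anti-involution $b\mapsto\bar b$. Call $b$ \emph{elementary} if $\bar b=\pm b$ and $b^2\in\RR$. \emph{We assume throughout that $\DD$ is generated by elementary elements.} Let $\fg$ be the real Lie algebra of skew-Hermitian finitary matrices over $\DD$. It is spanned by the matrices $L_{ij}(b)=e_{ij}b-e_{ji}\bar b$. They satisfy $L_{ij}(b)=-L_{ji}(\bar b)$ and
\begin{equation}\label{bracket}
[L_{ij}(a),L_{kl}(b)]=\delta_{jk}L_{il}(ab)-\delta_{jl}L_{ik}(a\bar b)-\delta_{ik}L_{jl}(\bar ab)+\delta_{il}L_{jk}(\bar a\bar b).
\end{equation}
The elements $E_{ij}:=L_{ij}(1)$ span a compact form $\fo$ of $\fo(\infty)$. A subscript $N$ indicates that all indices are at most $N$. Let $G_N$ be the simply connected group of $\fg_N$, and let $G=\varinjlim G_N$. Unitary representations of $G$ are assumed continuous on each $G_N$. For $Y\in\fg$ we denote by $D(Y)$ the domain of the generator of the corresponding one-parameter group.

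For a unitary representation $H$, let $H^{(n)}$ be the space of vectors killed by all $E_{ij}$ with $i,j>n$. We call $H$ \emph{admissible} if $\bigcup_nH^{(n)}$ is dense.

The symmetric pairs of compact type come from the following inclusions $\DD\supset\DD_0$, where $\FF=\RR,\CC,\mathbb H$.
$$\begin{array}{ll|ll}
\FF\oplus\FF\supset\FF&U(\infty,\FF)^2\supset U(\infty,\FF)&M_2(\FF)\supset\FF\oplus\FF&U(2\infty,\FF)\supset U(\infty,\FF)^2\\
\CC\supset\RR&U(\infty)\supset O(\infty)&\mathbb H\supset\CC&Sp(\infty)\supset U(\infty)\\
M_2(\RR)\supset\CC&O(2\infty)\supset U(\infty)&M_2(\CC)\supset\mathbb H&U(2\infty)\supset Sp(\infty)
\end{array}$$
In each case $\DD=\DD_0\oplus\DD_0b$ is graded, $b$ is elementary, and $\DD_0$ is generated by elementary elements. Multiplying the product of any two odd elements by $-1$ gives the noncompact dual, and multiplying it by $0$ gives the motion group. The subalgebra $\fk$ attached to $\DD_0$ contains $\fo$. Hence representations admissible for $(G,K)$ in Olshanski's sense are admissible in ours.

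We use four known results.

\smallskip
(F1) \cite{K,O1} An admissible $H$ decomposes over $\fo$ as $\bigoplus_{d\ge0}(M_d\otimes\ell^{\otimes d})^{S_d}$, where $M_d$ is a unitary representation of the symmetric group $S_d$. Bounded $\fo$-intertwiners come from $S_d$-intertwiners of the spaces $M_d$.

(F2) \cite{PStyr,DPS} For a partial matching $P$ of $k$ positions, let $c_P:V^{\otimes k}\to V^{\otimes k-2|P|}$ be the contraction along $P$. The maps $s\circ c_P$ with $k-2|P|=r$ and $s\in S_r$ form a basis of $\Hom_\fo(V^{\otimes k},V^{\otimes r})$. Each nonzero submodule of $V^{\otimes r}$ contains a nonzero traceless tensor.

(F3) \cite{Nel,NS,FSSS} In a unitary representation of a connected Lie group, elements of the Lie algebra are essentially skew-adjoint on smooth vectors. Symmetric central elements of the enveloping algebra are essentially self-adjoint, and their spectral projections commute with the group. A vector in the domain of all powers of the Laplacian is smooth. Conversely, a skew-symmetric action of a finite-dimensional Lie algebra on a dense invariant space of analytic vectors integrates to the simply connected group, and this space is a core for each generator.

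(F4) \cite{DR,Mu} Let $\cR$ be a symmetric $C^*$-tensor category with duals, direct sums and subobjects, such that $\operatorname{End}(\mathbf 1)=\CC$. There is a unitary symmetric tensor functor $\omega$ from $\cR$ to finite-dimensional graded Hilbert spaces, unique up to unitary isomorphism. The unitary tensor automorphisms of $\omega$ form a compact group, and $\omega$ identifies $\cR$ with the category of its finite-dimensional unitary representations.

\smallskip
In the notation of (F1), let $H^f$ be the algebraic direct sum of the spaces $(M_d\otimes V^{\otimes d})^{S_d}$, with algebraic tensor products. We call its elements \emph{finite vectors}. Thus $H^f$ is a direct sum of objects of $\mathbb T_{\fo(\infty)}$.

\section{Finite vectors}

In this section $H$ is irreducible and admissible. For $Y\in\fg$, let $Y^{[m]}$ be obtained by adding $m$ to all indices.

\begin{lemma}\label{far}
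For each $Y\in\fg$ there is a probability measure $\mu_Y$ on $\RR$ such that
$$\langle e^{tY^{[n]}}v,w\rangle=\widehat{\mu_Y}(t)\langle v,w\rangle\qquad\text{for all $n$ and all }v,w\in H^{(n)}.$$
\end{lemma}
\begin{proof}
The elements $Y^{[m]}$, $m\ge n$, are conjugate by rotations of the coordinates with index greater than $n$. So $\langle e^{tY^{[m]}}v,w\rangle$ does not depend on $m\ge n$, and $e^{tY^{[m]}}$ has a weak limit as $m\to\infty$. The limit commutes with $G$, hence is a scalar. Take for $\mu_Y$ the spectral measure of $-iY^{[n]}$ at a unit vector of $H^{(n)}$.
\end{proof}

In particular, if one nonzero vector of $H^{(n)}$ lies in $D(Y^{[n]})$, then $\mu_Y$ has a finite second moment. In that case $H^{(m)}\subset D(Y^{[m]})$ for all $m$.

Fix an elementary $b\notin\RR$, and put $\kappa=\bar bb$ and $X_{ij}=L_{ij}(b)=\pm X_{ji}$. Let $\fp_N$ be spanned by the $X_{ij}$ and the $X_{ii}-X_{jj}$ with $i\ne j$ and $i,j\le N$. For $N\ge5$ this is an irreducible $\fo_N$-module, of dimension between $\binom N2$ and $\binom{N+1}2$. Choose a basis $\{X_\alpha\}$ which is orthonormal for an invariant form and contains the $X_{ij}$, $i<j$. Then $\fs_N=\fo_N\oplus\fp_N$ is a Lie algebra, and
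$$\Omega_N=-\sum_\alpha X_\alpha^2-\kappa\sum_{i<j}E_{ij}^2$$
is central in $U(\fs_N)$. Indeed, it is a multiple of the Casimir element if $\kappa\ne0$, and $\fp_N$ is abelian if $\kappa=0$.

We say that $w$ has \emph{degree at most $d$} over $\fo_N$ if all its $\fo_N$-types occur in $\bigoplus_{r\le d}(\CC^N)^{\otimes r}$. Then $\|E_{ij}w\|\le d\|w\|$. If such a $w$ lies in a bounded spectral subspace of $\Omega_N$, it is $\fs_N$-smooth by (F3), and $X_{ij}w$ has degree at most $d+2$.

\begin{lemma}\label{estimate}
Let $w$ be $\fs_N$-smooth of degree at most $d$. Assume that $E_{kl}w=0$ for all $k,l$ in a subset $F\subset\{1,\dots,N\}$ with $|F|\ge8$. Then for $i\neq j$ and distinct $k,l\in F$ we have
$$\|X_{ij}w\|\le C\big(\|X_{kl}w\|+\|w\|\big),$$
where $C$ depends only on $d$ and $\kappa$.
\end{lemma}
\begin{proof}
Let $F'\subset F\setminus\{i,j\}$ have at least five elements. For $k,l\in F'$ put $w_l=E_{li}w$ and $u_{kl}=X_{kj}w_l$. The map $e_k\otimes e_l\mapsto u_{kl}$ commutes with rotations of the coordinates in $F'$. Therefore
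$$\langle u_{kl},u_{mn}\rangle=\alpha\,\delta_{km}\delta_{ln}+\beta\,\delta_{kn}\delta_{lm}+\gamma\,\delta_{kl}\delta_{mn},\qquad|\beta|\le\alpha.$$
Let $k\ne l$. Then $u_{kl}=E_{li}X_{kj}w$, so $\alpha\le(d+2)^2\|X_{kj}w\|^2$. Moreover $[X_{kj},X_{lj}]=-\kappa E_{kl}$, whence
$$\gamma=\langle X_{kj}w_k,X_{lj}w_l\rangle=\langle X_{lj}w_k,X_{kj}w_l\rangle-\kappa\langle E_{kl}w_k,w_l\rangle.$$
The first term on the right is $\beta$. Thus $\|u_{kk}\|^2=\alpha+\beta+\gamma\le3\alpha+|\kappa|d^3\|w\|^2$. From $X_{ij}=[E_{ik},X_{kj}]$ we get $X_{ij}w=E_{ik}X_{kj}w+u_{kk}$, and so
$$\|X_{ij}w\|\le C'\big(\|X_{kj}w\|+\|w\|\big).$$
Apply this once more, with $(j,k)$ in place of $(i,j)$. It remains to note that $\|X_{kl}w\|$ is the same for all distinct $k,l\in F$.
\end{proof}

\begin{lemma}\label{variance}
The measure $\mu=\mu_{X_{12}}$ has a finite second moment.
\end{lemma}
\begin{proof}
Take a unit vector $v\in H^{(n)}$. Let $\fs_N$, $N\ge10$, act through its shift by $n$, and let $X$ denote the action of $X_{12}$. The vector $v$ is $\fo_N$-invariant, and $\Omega_N'=\Omega_N/\dim\fp_N$ is nonnegative on invariant vectors. Constants below do not depend on $N$ or $r$.

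For $r\ge0$, let $v_r$ be the component of $v$ in the spectral subspace $4^r\le\Omega_N'<4^{r+1}$. Since $\fp_N$ is irreducible, $\|Xv_r\|^2=\langle\Omega_N'v_r,v_r\rangle$, so
$$4^r\|v_r\|^2\le\|Xv_r\|^2\le4^{r+1}\|v_r\|^2.$$
The vector $w=Xv_r$ lies in the same spectral subspace, has degree at most $2$, and is invariant under rotations of $N-2$ coordinates. For two of these coordinates $k\ne l$,
$$\tbinom{N-2}2\|X_{kl}w\|^2\le\sum_\alpha\|X_\alpha w\|^2\le\Big(4^{r+1}\dim\fp_N+4|\kappa|\tbinom N2\Big)\|w\|^2.$$
Lemma \ref{estimate} now gives $\|X^2v_r\|\le C4^r\|v_r\|$. By the Paley--Zygmund inequality, the spectral measure of $-iX$ at $v_r$ gives mass at least $\varepsilon\|v_r\|^2$ to the set $\{|x|\ge2^{r-1}\}$, for a constant $\varepsilon>0$. The spectral projections of $X$ and $\Omega_N$ commute, so
$$\varepsilon\sum_{r\ge R}\|v_r\|^2\le\mu\{|x|\ge2^{R-1}\}.$$
Choose $R$ such that the right side is at most $\varepsilon/2$, and let $v^N$ be the component of $v$ in the subspace $\Omega_N'<4^R$. Then $\langle v^N,v\rangle\ge1/2$ and $\|Xv^N\|\le2^R$ for all $N$. A weak limit point of the $v^N$ is nonzero, lies in $H^{(n)}$, and belongs to $D(X)$ because $X$ is closed. The remark after Lemma \ref{far} finishes the proof.
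\end{proof}

\begin{theorem}\label{smooth}
For each $Y\in\fg$ we have $H^f\subset D(Y)$ and $YH^f\subset H^f$. In this way $H^f$ is a $\fg$-module.
\end{theorem}
\begin{proof}
Let $\fg'=\{Y\in\fg\mid H^f\subset D(Y)\}$. By (F3), whether $v\in D(Y)$ can be tested by pairing with $G_N$-smooth vectors. Hence $\fg'$ is a subspace, and it is stable under rotations.

Let $Y\in\fg'$, and let $v\in H^f$ have components only in degrees at most $d$. Then $Yv$ lies in some $H^{(n)}$ and has degree at most $d+2$ over every large $\fo_N$. A nonzero component of $Yv$ in $M_r\otimes V^{\otimes r}$ would, by (F2), generate an $\fo_N$-type given by a partition of $r$. So $r\le d+2$, and $Yv\in H^f$. Pairing with smooth vectors again shows that $\fg'$ is a Lie subalgebra which acts on $H^f$.

Let $b$ be elementary, $i\neq j$, and $v\in H^f\cap H^{(n)}$ with $n\ge i,j$. Let $Q$ be a bounded spectral projection of $\Omega_{n+8}$. Lemmas \ref{estimate} and \ref{variance} give
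$$\|X_{ij}Qv\|\le C\big(\|X_{n+1,n+2}v\|+\|v\|\big)<\infty.$$
Letting $Q\to1$ we find $X_{ij}\in\fg'$. By (\ref{bracket}), $\fg'$ therefore contains $L_{ij}(a)$ and $L_{ii}(a)-L_{jj}(a)$ for all $a\in\DD$ and $i\ne j$.

Finally, let $Y=L_{11}(a)$. By Lemma \ref{far}, $\mu_{Y-Y^{[1]}}$ is the convolution of $\mu_Y$ with its reflection. It has a finite second moment, hence so does $\mu_Y$. Thus $v\in D(Y^{[n]})$, and consequently $v\in D(Y)$.
\end{proof}

\section{The action on multiplicity spaces}

\subsection{Local operators}
Let $M=(M_d)$ be a sequence of unitary $S_d$-representations, and define $H$ and $H^f$ as in Section 2. We refer to the $d$ positions permuted by $S_d$ as \emph{legs}. Write $\Pi$ for the projection onto $S_d$-invariants, and put $[\phi;\xi]=\sqrt{d!}\,\Pi(\phi\otimes\xi)$ for $\phi\in M_d$ and $\xi\in V^{\otimes d}$. If $\xi$ is a product of distinct basis vectors, then $\|[\phi;\xi]\|=\|\phi\|$. By (F2), each $\fo$-homomorphism $\Psi:V^{\otimes k}\to H^f$ has a unique expansion
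\begin{equation}\label{expansion}
\Psi(\xi)=\sum_P[\psi_P;c_P(\xi)],\qquad\psi_P\in M_{k-2|P|}.
\end{equation}

A \emph{local operator} of type $(p,q)$ is a family of linear maps $T:M_{p+d}\to M_{q+d}$, $d\ge0$, commuting with the permutations of the last $d$ legs. It is \emph{bounded} if the norms are bounded uniformly in $d$. Using permutations, we can apply $T$ to any $p$ legs. Tensor notation shows which ones: for instance, $1\otimes T$ is the operator of type $(p+1,q+1)$ which skips the first leg. The transposition of two legs is denoted by $\sigma$.

For index sequences $I$ and $J$ of lengths $q$ and $p$, let $e_{IJ}:V^{\otimes p}\to V^{\otimes q}$ be the corresponding matrix unit. Define an operator $T_I^J$ on $H^f$ by
\begin{equation}\label{quant}
T^J_I=\frac{\sqrt{(p+d)!\,(q+d)!}}{d!}\;\Pi\,\big(T\otimes(e_{IJ}\otimes1)\big)\quad\text{in degree }p+d,
\end{equation}
and by zero in degrees below $p$. On $[\phi;e_{k_1}\otimes\dots\otimes e_{k_n}]$ it acts as follows: choose distinct legs with labels $J$ in all possible ways, apply $T$ to them, and label the new legs by $I$. This gives \emph{Wick's rule}. Namely, $S_I^JT_{I'}^{J'}$ is a sum over the partial matchings of inputs of $S$ with outputs of $T$. Each term is the product of the Kronecker symbols of the matched indices with the operator (\ref{quant}) of the corresponding partial composition of $S$ and $T$.

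\subsection{Systems}
\begin{definition}
A \emph{system} consists of $M$, bounded local operators $A(b)$ of type $(1,1)$ and $\eta(b)$ of type $(0,2)$, and numbers $c(b)\in i\RR$, all real-linear in $b\in\DD$. We require that any two of the operators $A(b)$, $\eta(b)$, $\eta(b)^*$ commute when applied to disjoint sets of legs, and that
\begin{gather}
A(1)=1,\quad A(\bar b)=A(b)^*,\quad\eta(\bar b)=-\sigma\eta(b),\quad c(\bar b)=-c(b),\label{R0}\\
A(ab)=A(a)A(b)+(1\otimes\eta(b)^*)(\eta(a)\otimes1),\label{R1}\\
\eta(ab)=(A(a)\otimes1)\eta(b)+(1\otimes A(\bar b))\eta(a),\label{R2}\\
c(ab-ba)=\eta(b)^*\sigma\eta(a)-\eta(a)^*\sigma\eta(b).\label{R3}
\end{gather}
A \emph{diagram} is a composition of permutations and of operators $A(b)$, $\eta(b)$, $\eta(b)^*$ applied to arbitrary legs. The system is \emph{pure} if all diagrams of type $(0,0)$ are scalars.
\end{definition}

To a system we attach the operators
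\begin{equation}\label{action}
L_{ij}(b)=\delta_{ij}c(b)+A(b)_i^j-A(\bar b)_j^i+\eta(b)_{ij}-(\eta(b)^*)^{ij}.
\end{equation}

\begin{proposition}\label{systems}
(a) For each system, (\ref{action}) integrates to an admissible representation, and all finite vectors are analytic. Closed invariant subspaces correspond to sequences of closed subspaces $M'_d\subset M_d$ stable under all diagrams.

(b) Each irreducible admissible representation comes from a unique system, and this system is pure.
\end{proposition}
\begin{proof}
(a) By (\ref{R0}) the operators (\ref{action}) are skew-symmetric and satisfy $L_{ij}(b)=-L_{ji}(\bar b)$. Expand $[L_{ij}(a),L_{kl}(b)]$ by Wick's rule. The terms without matchings cancel, because operators on disjoint legs commute. Consider the terms in which only $j$ and $k$ are matched. Those with output $i$ and input $l$ add up to the right side of (\ref{R1}), and those with outputs $i,l$ add up to the right side of (\ref{R2}). The other two kinds give the negatives of the adjoints. The coefficient of $\delta_{jk}\delta_{il}$ is the right side of (\ref{R3}), whereas in (\ref{bracket}) it is $c(ab)+c(\bar a\bar b)=c(ab-ba)$. All remaining terms are obtained from these by the symmetry $L_{ij}(b)=-L_{ji}(\bar b)$. Hence (\ref{bracket}) holds. Also $\eta(1)=0$ by (\ref{R2}), so $\fo$ acts in the standard way.

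By (\ref{quant}), an element $Y\in\fg$ has norm at most $C_Y(d+2)$ in degrees at most $d$, and it raises the degree by at most two. So finite vectors are analytic, with a radius of convergence depending only on $Y$, and (F3) applies. By (F1), a projection commuting with $G$ comes from projections on the $M_d$. By the uniqueness in (\ref{expansion}), such a family commutes with (\ref{action}) if and only if it commutes with all diagrams. In that case it commutes with $G$, since $H^f$ is a core.

(b) By Theorem \ref{smooth} we may apply (\ref{expansion}) to the map
$$e_i\otimes e_j\otimes\xi\mapsto L_{ij}(b)[\phi;\xi].$$
Put $e_n$ in two given positions of $\xi$, and pair the result with a fixed finite vector. For large $n$ the pairing vanishes, as $L_{ij}(b)$ is skew-symmetric. On the other hand, for large $n$ only the $P$ which match these two positions contribute. By uniqueness, $\psi_P=0$ for all such $P$.

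The remaining matchings are of five kinds. They give the five terms of (\ref{action}), at first with arbitrary linear local operators as coefficients. Skew-symmetry and the identity $L_{ij}(b)=-L_{ji}(\bar b)$ yield the form (\ref{action}) and the relations (\ref{R0}). The coefficients have everywhere defined adjoints, so they are bounded on each $M_d$.

Put $v=[\phi;e_1\otimes\dots\otimes e_d]$. Then $\|\eta(b)\phi\|=\|L_{d+1,d+2}(b)v\|$ and $\langle c(b)\phi,\phi\rangle=\langle L_{d+1,d+1}(b)v,v\rangle$. So by Lemma \ref{far}, $\eta(b)$ is bounded uniformly in $d$, and $c(b)$ is a scalar. The calculation in (a) can be read backwards, by the uniqueness in (\ref{expansion}). It gives the commutation on disjoint legs and (\ref{R1})--(\ref{R3}). Let $\alpha_d$ be the largest norm of $A(b)$ on $M_d$ for $b$ in a unit ball of $\DD$. Relation (\ref{R1}) with $a=\bar b$ gives $\alpha_d^2\le C(\alpha_d+1)$, so the $A(b)$ are bounded as well.

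Finally, a diagram of type $(0,0)$ commutes with all diagrams. It therefore defines a bounded operator commuting with $G$, and is a scalar.
\end{proof}

\section{Diagrams as a tensor category}

Fix a pure system. Regard a bounded local operator of type $(p,q)$ as an operator $\bigoplus_dM_{p+d}\to\bigoplus_dM_{q+d}$, and let $\cC(p,q)$ be the weakly closed span of the diagrams of this type. Commutation on disjoint legs survives in the closure, since multiplication is separately continuous. So $\cC$ is a symmetric $C^*$-tensor category with objects $\mathsf X^{\otimes p}$, and $\cC(0,0)=\CC$. We adjoin finite direct sums and images of projections, and we identify a projection with its image.

The elements of the Hilbert space $\cC(0,2)$ are called \emph{cups}, and their adjoints are \emph{caps}. Two cups $\xi,\zeta$ have a \emph{zigzag}
$$\xi\diamond\zeta=(1\otimes\zeta^*)(\xi\otimes1)\in\cC(1,1).$$
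We have $T(\xi\diamond\zeta)=((T\otimes1)\xi)\diamond\zeta$ and $(\xi\diamond\zeta)^*=\sigma\zeta\diamond\sigma\xi$. Hence the zigzags span a self-adjoint two-sided ideal $\cI$ in the von Neumann algebra $\cC(1,1)$. Its weak closure equals $e\,\cC(1,1)$ for a central projection $e$. Put $e'=1-e$.

\begin{lemma}\label{rigid}
(a) The projection $e$ is an orthogonal sum of projections $p_\alpha\in\cI$.

(b) Each projection $p\in\cI$ has a dual object, given by a projection in a matrix algebra over $\cI$.

(c) For each cup $\xi$ we have $(e\otimes e')\xi=(e'\otimes e)\xi=0$.
\end{lemma}
\begin{proof}
(a) Take a maximal orthogonal family of nonzero projections in $\cI$, and let $r$ be the complement of its sum in $e$. If $r\ne0$, then $r\cI r$ contains a nonzero positive element. Its spectral projections for the intervals $[\varepsilon,\infty)$, $\varepsilon>0$, lie in $\cI$. This contradicts maximality.

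(b) Write $p=\sum_{i=1}^m\xi_i\diamond\zeta_i$. We may assume $(p\otimes1)\xi_i=\xi_i$ and $(1\otimes p)\zeta_i=\zeta_i$. Put $\mathsf Y=\mathsf X^{\oplus m}$. The morphisms
$$u=(\xi_i):\mathbf 1\to p\otimes\mathsf Y,\qquad v=(\zeta_i^*):\mathsf Y\otimes p\to\mathbf 1$$
satisfy $(1\otimes v)(u\otimes1)=1_p$. It follows that $q=(v\otimes1)(1\otimes u)$ is an idempotent endomorphism of $\mathsf Y$ whose image is dual to $p$. The entries of $q$ lie in $\cI$, and so do those of its range projection.

(c) Let $\xi=(p\otimes e')\xi$ with $p$ as in (b). The morphism $h=(v\otimes1)(1\otimes\xi):\mathsf Y\to\mathsf X$ has entries in $\cI$ and satisfies $h=e'h$. So $h=0$, and $\xi=(1\otimes h)u=0$. Now use (a) and $\sigma$.
\end{proof}

Consequently $\eta(b)=\eta_e(b)+\theta(b)$, where $\eta_e(b)=(e\otimes e)\eta(b)$ and $\theta(b)=(e'\otimes e')\eta(b)$. The operators $A(b)$ commute with $e$. So, up to permutations of legs, each diagram is a sum of tensor products of an \emph{$e$-diagram}, made of $eA$ and $\eta_e$, with an \emph{$e'$-diagram}, made of $e'A$ and $\theta$.

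\subsection{The rigid part}\label{rigidpart}
Let $\cR$ be the full subcategory generated by the $p_\alpha$ and their duals under tensor products, sums and subobjects. Then (F4) applies to $\cR$. By Lemma \ref{rigid}(b), each simple summand of a dual of $p_\alpha$ embeds in some $p_\beta$. So the $p_\alpha$ alone generate $\cR$.

Choose $\omega$ as in (F4), and put $\cH=\bigoplus_\alpha\omega(p_\alpha)$. A morphism $T:e^{\otimes p}\to e^{\otimes q}$ is a matrix of morphisms of $\cR$. As $\omega$ is isometric, applying it to the entries gives a bounded operator $\omega(T):\cH^{\otimes p}\to\cH^{\otimes q}$. This respects adjoints and tensor products. It also respects composition, since each entry of a product is a convergent series in a finite-dimensional space of morphisms.

\begin{lemma}\label{group}
The group $\Gamma$ of unitary tensor automorphisms of $\omega$ is the group of all even unitary operators on $\cH$ which commute with the $\omega(eA(b))$ and fix the vectors $\omega(\eta_e(b))$.
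\end{lemma}
\begin{proof}
The group $\Gamma$ acts on $\cH$ by such operators, and it acts faithfully because the $p_\alpha$ generate $\cR$. Conversely, the tensor powers of such an operator commute with $\omega(T)$ for every $e$-diagram $T$. By Kaplansky's density theorem the same holds for all morphisms $T:e^{\otimes p}\to e^{\otimes q}$. So the operator defines a tensor automorphism of $\omega$.
\end{proof}

\subsection{The complementary part}
Let $\DD^c$ be the quotient of $\DD\otimes_\RR\CC$ by the intersection of the kernels of its $*$-representations on Hilbert spaces. It is a finite-dimensional $C^*$-algebra, possibly zero. By (\ref{R1}), $b\mapsto e'A(b)$ is multiplicative, so it extends to $\DD^c$. Therefore the finite-dimensional $C^*$-algebra $\DD^c_s=(\DD^c)^{\otimes s}\rtimes S_s$ acts on $e'^{\otimes s}$. Put $\cK=(e'\otimes e')\cC(0,2)$, and let $B(a)$ be the action of $A(a)\otimes1$ on $\cK$.

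\begin{lemma}\label{normal}
The space $\cK$ is spanned by the vectors $B(a)\theta(b)$. Each $e'$-diagram is a scalar multiple of a composition of the following form: first caps from $\cK$ on some pairs of legs, then an element of some $\DD^c_s$, then cups from $\cK$ on some pairs of legs. This expression depends only on the diagram and on $(\cK,\sigma,B,\theta)$.
\end{lemma}
\begin{proof}
Absorb into each cup and cap the operators $A(b)$ on its legs. If a cup and a cap are joined along exactly one leg, the diagram contains an element of $e'\cI=0$ and vanishes. If they are joined along both legs, they contribute a scalar product in $\cK$. What remains has the stated form. In particular, the vectors $(A(a)\otimes A(a'))\theta(b)$ span a dense subspace of $\cK$. This subspace is finite-dimensional, and (\ref{R2}) eliminates $a'$.
\end{proof}

\section{The unitary dual}

\subsection{Fock representations}
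\begin{definition}\label{datum}
A \emph{datum} $\bd$ consists of the following.
\begin{enumerate}
\item[(i)] A graded Hilbert space $\cH$ with a unital action $\rho$ of $\DD$ by even bounded real-linear operators. The antilinear part of each $\rho(b)$ is Hilbert--Schmidt. The operator $\rho(\bar b)$ is adjoint to $\rho(b)$ for the form $\operatorname{Im}\langle\cdot,\cdot\rangle$ on $\cH_{\bar0}$, and for the form $\operatorname{Re}\langle\cdot,\cdot\rangle$ on $\cH_{\bar1}$.
\item[(ii)] A Hilbert space $\cK$ with a unitary involution $\sigma$, a unital $*$-representation $B$ of $\DD$ commuting with $\sigma B\sigma$, and a real-linear map $\theta:\DD\to\cK$ such that
$$\theta(\bar b)=-\sigma\theta(b),\qquad\theta(ab)=B(a)\theta(b)+\sigma B(\bar b)\sigma\,\theta(a).$$
\item[(iii)] A real-linear map $c:\DD\to i\RR$ with $c(\bar b)=-c(b)$ which satisfies (\ref{R3}) for $\eta=\eta_e\oplus\theta$.
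\end{enumerate}
Here we write $\rho(b)=A_e(b)+\eta_e(b)$ for the decomposition into linear and antilinear parts, and identify $u\otimes v\in\cH\otimes\cH$ with the antilinear operator $h\mapsto\langle v,h\rangle u$. We require $\bd$ to be \emph{reduced}: the vectors $B(a)\theta(b)$ span $\cK$, and no proper closed $A_e(\DD)$-stable subspace of $\cH$ contains the ranges of all $\eta_e(b)$.
\end{definition}

The conditions in (i) say precisely that $A_e$ and $\eta_e$ satisfy (\ref{R0})--(\ref{R2}) on the graded tensor powers of $\cH$. Let $\Gamma(\bd)$ be the group of even unitary operators on $\cH$ commuting with $\rho(\DD)$.

Let $U_1,\dots,U_m$ be the irreducible representations of $\DD^c$. For a tuple of partitions $\bl=(\lambda^1,\dots,\lambda^m)$ of total size $s$ we have the \emph{tensor representation}
$$T_{\bl}=\bigotimes_i\mathbb S_{\lambda^i}(U_i\otimes\ell)=(N_{\bl}\otimes\ell^{\otimes s})^{S_s}.$$
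The $N_{\bl}$ are exactly the irreducible representations of $\DD^c_s$. Consider the completed Fock space
$$\cF(\bd)=\mathbf S(\cH\otimes\ell)\otimes\mathbf S\big((\cK\otimes\ell^{\otimes2})^{S_2}\big).$$
The multiplicity spaces of $\cF(\bd)\otimes T_{\bl}$ are
\begin{equation}\label{model}
M_d=\bigoplus\cH^{\otimes I}\otimes\cK^{\otimes P}\otimes N_{\bl}.
\end{equation}
The sum runs over the ways to divide the $d$ legs into a set $I$, a family $P$ of disjoint pairs, and a set of $s$ further legs. Reversal of a pair acts on its factor $\cK$ by $\sigma$.

Let $A(b)$ act on a leg through $A_e$, $B$ or $\DD^c_s$, according to the kind of the leg. Let $\eta(b)$ be the sum of two insertions: that of $\eta_e(b)$ as two new legs in $I$, and that of $\theta(b)$ as a new pair in $P$. Operators on disjoint legs commute. A zigzag involving a cup or cap from $\cK$ vanishes, since such a cap is nonzero only on a pair belonging to $P$. So (\ref{R0})--(\ref{R3}) reduce to Definition \ref{datum}. Diagrams of type $(0,0)$ do not touch the existing legs and are scalars. We obtain a pure system, and thus an admissible representation on $\cF(\bd)\otimes T_{\bl}$ which commutes with $\Gamma(\bd)$.

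On $\mathbf S(\cH\otimes\ell)$, formula (\ref{action}) is the usual quadratic formula for the Weil and spinor representations. On the second factor of $\cF(\bd)$ it is the Gaussian representation of an affine isometric action.

\subsection{Classification}
For an irreducible unitary representation $\pi$ of $\Gamma(\bd)$, put
$$H(\bd,\pi,\bl)=\Hom_{\Gamma(\bd)}\big(\pi,\cF(\bd)\big)\otimes T_{\bl}.$$

\begin{proposition}\label{irreducible}
The group $\Gamma(\bd)$ is compact. The representation $H(\bd,\pi,\bl)$ is nonzero and irreducible. It determines $\bl$, and it determines the pair $(\bd,\pi)$ up to isomorphism.
\end{proposition}
\begin{proof}
Apply Section 5 to the system (\ref{model}). Zigzags vanish on legs outside $I$. On $\cH$, the zigzag $\eta_e(b)\diamond\sigma\eta_e(b)$ equals, up to the parity operator, the product of the antilinear operator $\eta_e(b)$ with its adjoint. So these two operators have the same closed range. Since $\bd$ is reduced, $e$ is the projection onto legs in $I$.

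Morphisms between powers of $e$ are therefore operators between tensor powers of $\cH$, and we may take $\omega(p)=p\cH$. By Lemma \ref{group}, $\Gamma=\Gamma(\bd)$. By (F4) this group is compact, $\pi$ occurs in a tensor power of $\cH$, and $\cC$ contains all $\Gamma$-intertwiners between tensor products of the spaces $p_\alpha\cH$. In particular $H(\bd,\pi,\bl)\ne0$. Its multiplicity spaces are obtained from (\ref{model}) by applying $\Hom_\Gamma(\pi,\cdot)$.

Let $M'$ be a nonzero closed subsystem. It is stable under $\cC$. Apply caps from $\cK$ to a nonzero vector of $M'$ as long as the result is nonzero. We end with a vector which has only components with $P=\varnothing$. After applying $e$, $e'$ and a permutation, we get a nonzero vector of $M'$ in
$$\Hom_\Gamma(\pi,\cH^{\otimes r})\otimes N_{\bl}$$
for some $r$. The $\Gamma$-intertwiners and $\DD^c_s$ together act irreducibly on the sum of these spaces over all $r$, so $M'$ contains them all. Cups from $\cK$ and permutations generate the rest. Irreducibility now follows from Proposition \ref{systems}(a).

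The category $\cC$ of $H(\bd,\pi,\bl)$ is obtained from that of (\ref{model}) by restriction. Restriction is isometric on cups, and it is faithful on $\cR$ because it preserves traces. So the representation determines $c$, the quadruple $(\cK,\sigma,B,\theta)$, and $\cR$ together with $eA$ and $\eta_e$. By the uniqueness in (F4) it determines $\bd$. Finally, let $f\subset e^{\otimes r}$ be a simple object of $\cR$. The projection $f\otimes e'^{\otimes k}$ is nonzero on $M_{r+k}$ for some $k$ if and only if $\omega(f)\simeq\pi$. The least such $k$ is $s$, and $\DD^c_s$ acts on the image by a multiple of $N_{\bl}$.
\end{proof}

\begin{theorem}\label{main}
The map $(\bd,\pi,\bl)\mapsto H(\bd,\pi,\bl)$ is a bijection from isomorphism classes of triples to equivalence classes of irreducible admissible representations of $G$.
\end{theorem}
\begin{proof}
Only surjectivity remains. Let $H$ be irreducible and admissible. By Proposition \ref{systems}(b) it comes from a pure system $M$. Section 5 provides $\cH$ with the operators $\omega(eA(b))$ and the vectors $\omega(\eta_e(b))$, as well as $(\cK,\sigma,B,\theta)$. By (\ref{R0})--(\ref{R3}), these objects and $c$ satisfy conditions (i)--(iii) of Definition \ref{datum}.

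We check that the resulting $\bd$ is reduced. For $\cK$ this is Lemma \ref{normal}. Let $\cH'$ be the smallest closed $A_e(\DD)$-stable subspace containing the ranges of the $\eta_e(b)$. Each output leg of an $e$-diagram of type $(0,2)$ leads, through operators $A(b)$, to a cup $\eta_e(b)$. Hence $\omega((e\otimes e)\xi)\in\cH'\otimes\cH'$ for every cup $\xi$. So $\omega(\cI)\cH\subset\cH'$, and $\cH'=\cH$ by Lemma \ref{rigid}(a).

Let $d$ be minimal with $M_d\ne0$. Decompose $M_d$ using $e$, $e'$ and the $p_\alpha$, and permute the legs. We find a unit vector $\phi\in M_d$ fixed by $f\otimes f'$, where $r+s=d$, $f\subset e^{\otimes r}$ is a simple object of $\cR$, and $f'$ is a minimal projection of $\DD^c_s$ acting on $e'^{\otimes s}$. Choose $\bl$ with $f'N_{\bl}\neq0$, and a unit vector $\phi'\in\omega(f)\otimes f'N_{\bl}$ in the system (\ref{model}).

We claim that for every diagram $T$ of type $(d,d)$,
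\begin{equation}\label{states}
\langle T\phi,\phi\rangle=\langle T\phi',\phi'\rangle.
\end{equation}
It suffices to treat $T=T_1\otimes T_2$, with $T_1$ an $e$-diagram of type $(r,r)$ and $T_2$ an $e'$-diagram of type $(s,s)$. As $f$ is simple, $fT_1f$ is a scalar multiple of $f$, and applying $\omega$ gives the same scalar in (\ref{model}). Write $T_2$ as in Lemma \ref{normal}; the expression is the same in both systems. If it contains a cap, both sides of (\ref{states}) vanish. Indeed, caps kill $\phi$ by the minimality of $d$, and caps from $\cK$ kill $\phi'$ by construction. Otherwise $T_2\in\DD^c_s$, and $f'T_2f'$ is a scalar multiple of $f'$. This proves the claim.

Put $v=[\phi;e_1\otimes\dots\otimes e_d]$, and define $v'$ likewise. By Wick's rule, (\ref{states}) implies $\langle uv,v\rangle=\langle uv',v'\rangle$ for all $u\in U(\fg_\CC)$. So $uv\mapsto uv'$ is an isometry of $\fg$-modules. These modules consist of analytic vectors, hence their closures are $G$-stable and the isometry commutes with $G$. Thus $H$ embeds in
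$$\cF(\bd)\otimes T_{\bl}=\bigoplus_\pi\pi\otimes H(\bd,\pi,\bl),$$
and by Proposition \ref{irreducible} it is one of the $H(\bd,\pi,\bl)$.
\end{proof}

\section{Symmetric pairs and annihilators in $U(\mathfrak{sl}(\infty))$}

Let $\fk\subset\fg$ be the Lie algebra attached to a unital subalgebra $\DD_0\subset\DD$ stable under the involution. This includes all the symmetric pairs of Section 2.

\begin{corollary}\label{pairs}
The irreducible unitary representations of $G$ in which vectors with large annihilator in $\fk$ are dense are the $H(\bd,\pi,\bl)$ for which $\eta_e$, $\theta$ and $c$ vanish on $\DD_0$.
\end{corollary}
\begin{proof}
Such a representation is admissible. For $Y\in\fk$ the measure $\mu_Y$ is concentrated at $0$, so $\eta$ and $c$ vanish on $\DD_0$ by the proof of Proposition \ref{systems}(b). Conversely, if they vanish, then (\ref{action}) shows that each finite vector has a large annihilator in $\fk$.
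\end{proof}

We make this explicit in the best known case.

\begin{corollary}\label{unitary}
The irreducible admissible representations of $(U(\infty)\times U(\infty),U(\infty))$ are parametrized by the following data:
\begin{enumerate}
\item integers $n_t\ge0$ for $t\in\RR\setminus\{\pm1\}$, with $\sum_tn_t|t^2-1|<\infty$;
\item two numbers $\gamma_+,\gamma_-\ge0$ and an integer;
\item irreducible representations $\pi_t$ of the groups $U(n_t)$, almost all trivial;
\item four partitions.
\end{enumerate}
\end{corollary}
\begin{proof}
Here $\DD=\CC\oplus\CC$ is generated by $\iota=(i,i)\in\DD_0$ and $b=(1,-1)$. The operator $\rho(\iota)$ is linear, with eigenspaces $\cH_\pm$ for the eigenvalues $\pm i$. Write $\rho(b)=A+J$, with $A$ self-adjoint and $J$ antilinear. Since $\rho(b)$ commutes with $\rho(\iota)$ and has square $1$, the operator $A$ preserves $\cH_\pm$, the operator $J$ interchanges them, $AJ=-JA$, and $J^2=1-A^2$. The operator $J^2$ is of trace class, nonpositive on $\cH_{\bar0}$ and nonnegative on $\cH_{\bar1}$. The condition that $\cH$ be reduced means that $J^2$ is injective. So $(\cH,\rho)$ is determined by the multiplicities $n_t$ of the eigenvalues of $A$ on $\cH_+$, which are subject only to (1). The eigenspaces with $|t|>1$ are even and those with $|t|<1$ are odd. Moreover $\Gamma(\bd)=\prod_tU(n_t)$.

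By Definition \ref{datum}(ii), $\theta(b)$ lies in the sum of the four joint eigenspaces on which $B$ and $\sigma B\sigma$ take opposite values at both $\iota$ and $b$. The involution $\sigma$ interchanges these spaces in pairs, so $(\cK,\theta)$ is determined by two norms $\gamma_\pm$. The right side of (\ref{R3}) vanishes, so $c$ is one real parameter. Changing it twists the representation by a real power of $\det(g_1g_2^{-1})$. Hence the values for which the representation descends from $G$ to $U(\infty)\times U(\infty)$ form a $\mathbb Z$-torsor, in which we fix an origin. Finally, $\DD^c=\CC^4$.
\end{proof}

The spherical representations are those with trivial data (3) and (4). So (1) and (2) recover the parameter set of the Edrei--Voiculescu theorem.

By \cite[Theorem 7.1]{PP}, each nonzero primitive ideal of $U(\mathfrak{sl}(\infty))$ has the form
$$I(x,y,Y_l,Y_r)=\operatorname{Ann}\big(\mathbf S(V)^{\otimes x}\otimes\mathbf\Lambda(V)^{\otimes y}\otimes\mathbb S_{Y_l}(V)\otimes\mathbb S_{Y_r}(V_*)\big),$$
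where $V_*$ is the conatural module. The simple objects of $\mathcal{OLA}$ yield exactly the ideals with $y=0$ \cite[Section 6]{PS}. Admissible representations yield all of them.

\begin{corollary}
Let $\mathfrak{sl}(\infty)$ act through the first factor of $U(\infty)\times U(\infty)$. Each ideal $I(x,y,Y_l,Y_r)$ is the annihilator of $H^f$ for some irreducible admissible $H$.
\end{corollary}
\begin{proof}
Take $n_2=x$, $n_0=y$, all other $n_t=0$, and $\gamma_\pm=0$. Let $\pi$ be trivial, and let $T_{\bl}$ be the completion of the module $T=\mathbb S_{Y_l}(V)\otimes\mathbb S_{Y_r}(V_*)$ over the first factor. Let $h$ run over an orthonormal eigenbasis of $\cH_+$, with eigenvalue $t$. Denote by $a_{hi}^*$ and $b_{hi}^*$ the creation operators of $h\otimes e_i$ and of $h'\otimes e_i$, where $h'$ is a unit multiple of $Jh$. Put
$$\psi_{hi}=\sqrt{(1+t)/2}\;a_{hi}+\sqrt{|1-t|/2}\;b_{hi}^*.$$
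For suitable phases of the $h'$, formula (\ref{action}) shows that the matrix unit $e_{ij}$, $i\ne j$, acts on $\cF(\bd)$ by $\sum_h\psi_{hi}^*\psi_{hj}$. The operators $\psi_{hi}$ and $\psi_{hi}^*$ satisfy the canonical commutation relations for $t=2$ and the anticommutation relations for $t=0$. So they generate a Weyl--Clifford algebra $\mathcal W$, which acts faithfully on $\mathbf S(V)^{\otimes x}\otimes\mathbf\Lambda(V)^{\otimes y}$.

No nonzero $w\in\mathcal W$ kills the vacuum of $\cF(\bd)$, since the top component of the resulting vector is the symbol of $w$, written in nonzero multiples of the $a_{hi}^*$ and $b_{hi}^*$. The vacuum is $\Gamma(\bd)$-invariant. Hence the annihilator of $H^f$ is the kernel of the homomorphism $U(\mathfrak{sl}(\infty))\to\mathcal W\otimes\operatorname{End}(T)$, and this kernel is $I(x,y,Y_l,Y_r)$.
\end{proof}

\begin{thebibliography}{FSSS}

\bibitem[DPS]{DPS} E. Dan-Cohen, I. Penkov, V. Serganova, A Koszul category of representations of finitary Lie algebras, Adv. Math. \textbf{289} (2016), 250--278.

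\bibitem[DR]{DR} S. Doplicher, J. Roberts, A new duality theory for compact groups, Invent. Math. \textbf{98} (1989), 157--218.

\bibitem[E]{E} A. Edrei, On the generating function of a doubly infinite, totally positive sequence, Trans. AMS \textbf{74} (1953), 367--383.

\bibitem[FSSS]{FSSS} M. Flato, J. Simon, H. Snellman, D. Sternheimer, Simple facts about analytic vectors and integrability, Ann. Sci. \'Ecole Norm. Sup. \textbf{5} (1972), 423--434.

\bibitem[K]{K} A. Kirillov, Representations of the infinite-dimensional unitary group, Dokl. Akad. Nauk SSSR \textbf{212} (1973), 288--290.

\bibitem[M]{Mu} M. M\"uger, Abstract duality theory for symmetric tensor $*$-categories, appendix to: H. Halvorson, Algebraic quantum field theory. In: Philosophy of Physics, Elsevier, 2007.

\bibitem[Nel]{Nel} E. Nelson, Analytic vectors, Ann. of Math. \textbf{70} (1959), 572--615.

\bibitem[NS]{NS} E. Nelson, W. Stinespring, Representation of elliptic operators in an enveloping algebra, Amer. J. Math. \textbf{81} (1959), 547--560.

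\bibitem[Ner]{Ner} Yu. Neretin, Sphericity and multiplication of double cosets for infinite-dimensional classical groups, Funct. Anal. Appl. \textbf{45} (2011), 225--239.

\bibitem[N1]{N1} N. Nessonov, A complete classification of the representations of $GL(\infty)$ containing the identity representation of the unitary subgroup, Mat. Sb. \textbf{130} (1986), 131--150.

\bibitem[N2]{N2} N. Nessonov, A complete classification of the admissible representations of infinite-dimensional classical matrix groups I, II, Mat. Fiz. Anal. Geom. \textbf{8} (2001) and \textbf{9} (2002).

\bibitem[Ok]{Ok} A. Okounkov, On representations of the infinite symmetric group, Zap. Nauchn. Sem. POMI \textbf{240} (1997), 166--228.

\bibitem[OO1]{OO1} A. Okounkov, G. Olshanski, Asymptotics of Jack polynomials as the number of variables goes to infinity, IMRN 1998, no. 13, 641--682.

\bibitem[OO2]{OO2} A. Okounkov, G. Olshanski, Limits of $BC$-type orthogonal polynomials as the number of variables goes to infinity, Contemp. Math. \textbf{417} (2006), 281--318.

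\bibitem[O1]{O1} G. Olshanski, Unitary representations of the infinite-dimensional classical groups $U(p,\infty)$, $SO_0(p,\infty)$, $Sp(p,\infty)$ and the corresponding motion groups, Funct. Anal. Appl. \textbf{12} (1978), 185--195.

\bibitem[O2]{O2} G. Olshanski, Unitary representations of infinite-dimensional pairs $(G,K)$ and the formalism of R. Howe. In: Representation of Lie Groups and Related Topics, Gordon and Breach, 1990, 269--463.

\bibitem[PP]{PP} I. Penkov, A. Petukhov, Primitive ideals of $U(\mathfrak{sl}(\infty))$, Bull. LMS \textbf{50} (2018).

\bibitem[PS]{PS} I. Penkov, V. Serganova, Large annihilator category $\mathcal O$ for $\mathfrak{sl}(\infty)$, $\mathfrak o(\infty)$, $\mathfrak{sp}(\infty)$, arXiv:1809.09394.

\bibitem[PStyr]{PStyr} I. Penkov, K. Styrkas, Tensor representations of classical locally finite Lie algebras. In: Developments and Trends in Infinite-Dimensional Lie Theory, Progr. Math. 288, Birkh\"auser, 2011, 127--150.

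\bibitem[Pi]{Pi} D. Pickrell, Separable representations for automorphism groups of infinite symmetric spaces, J. Funct. Anal. \textbf{90} (1990), 1--26.

\bibitem[VK]{VK} A. Vershik, S. Kerov, Characters and factor representations of the infinite unitary group, Soviet Math. Dokl. \textbf{26} (1982), 570--574.

\bibitem[V]{V} D. Voiculescu, Repr\'esentations factorielles de type II$_1$ de $U(\infty)$, J. Math. Pures Appl. \textbf{55} (1976), 1--20.

\end{thebibliography}
\end{document}
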